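\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\g}{\mathsf p}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\wid}{wid}

\title[Directed landscape limit of entanglement]{Directed landscape limit of entanglement in Haar random quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

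\begin{document}

\begin{abstract}
We consider the brickwork circuit of Haar random gates on a chain of qudits of dimension $q$, at depths $q^8\ll T\le q^{17/2}$. We show that its second R\'enyi operator entanglement converges, in finite-dimensional distributions, to the directed landscape. Jointly, the entanglement of an evolving state converges to the KPZ fixed point. For a product initial state the entropy has GOE Tracy--Widom fluctuations of size $(T/128q^8)^{1/3}$. This proves a conjecture of Nahum, Ruhman, Vijay and Haah for the second R\'enyi entropy in this range of depths. The proof starts from a discrete stochastic heat equation for the purity, whose quadratic variation is identified using four replicas. We then trap its Laplace transforms between those of two continuum equations with slightly different noise coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

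\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation
$\partial_t\mathcal H=\frac12\partial_x^2\mathcal H+\frac12(\partial_x\mathcal H)^2+b\xi$,
with $\xi$ a space-time white noise, is solved by the logarithm of the stochastic heat equation
\begin{equation}\label{she}\tag{SHE}
\partial_t\cZ=\tfrac12\partial_x^2\cZ+b\,\cZ\xi .
\end{equation}
Write $\cZ_b(s,y;t,x)$ for the solution started from $\delta_y$ at time $s$. Wu \cite{Wu} proved that over long times $\log\cZ_b$ rescales to the directed landscape $\cL(s,y;t,x)$ of \cite{DOV}. The landscape is expected to be the universal limit of random planar growth. It contains the KPZ fixed point \cite{MQR} and the Tracy--Widom laws as marginals.

Nahum, Ruhman, Vijay and Haah \cite{NRVH} conjectured that entanglement in a noisy quantum chain belongs to this universality class: after time $T$ it should fluctuate by $T^{1/3}$ and be correlated over distances $T^{2/3}$. This paper concerns the standard model for that conjecture.

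Put a qudit $\mathbb C^q$ at each site $i\in\Z+\frac12$, and call the integers \emph{bonds}. For $t\ge1$ and $x\equiv t \pmod 2$, let $U_{t,x}$ be independent Haar distributed elements of $U(q^2)$, acting on the sites $x\pm\frac12$. Layer $t$ of the circuit applies all the gates $U_{t,\cdot}$.

An \emph{initial state} is a deterministic pure state of the chain and of two finite-dimensional reference systems, placed at $-\infty$ and $+\infty$, in which all but finitely many qudits are in the state $|0\rangle$. We prepare it at an even time $s$ and let $\psi_t$ be the result of applying layers $s+1,\dots,t$. If $\rho$ is the reduced density matrix of everything to the left of the bond $x$, then the \textbf{purity} and the \textbf{second R\'enyi entropy} are
\[
Z_t(x):=\Tr\rho^2,\qquad S_t(x):=-\log Z_t(x).
\]
They depend only on the gates $U_{r,y}$ with $|y-x|\le t-r$, so each of them is computed in finite dimensions.

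One initial state is of special interest. At time $s$, entangle each qudit in a large interval maximally with a partner. Put the partners of the sites $i<y$ in the left reference system and the others in the right one, so that $Z_s(z)=q^{-|z-y|}$ in that interval. The resulting entropy $S_t(x)$ does not depend on the interval once it is large. It is the \textbf{operator entanglement} $S^{\rm op}(s,y;t,x)$ of the circuit, which in the picture of \cite{JHN} is the cost of the entanglement membrane joining $(s,y)$ to $(t,x)$.

Given a depth $T$, define
\begin{equation}\label{scales}
v_q:=\log\frac{q^2+1}{2q}+\frac1{384\,q^8},\qquad \sigma:=\Big(\frac{T}{32\,q^8}\Big)^{1/3},\qquad D:=\sqrt{2\sigma T}.
\end{equation}
Let $[a]$ be the largest even integer not exceeding $a$. Our main results are the following.

\begin{thm}\label{main}
Let $q\to\infty$, and let $T=T_q$ be even with $T/q^8\to\infty$ and $T\le q^{17/2}$. For $0\le s<t\le1$ and $x,y\in\R$ put
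\[
\cL_q(s,y;t,x):=-\sigma^{-1}\Big(S^{\rm op}\big([sT],[yD];[tT],[xD]\big)-v_q\big([tT]-[sT]\big)-4\log q\Big).
\]
Then the finite-dimensional distributions of $\cL_q$ converge to those of the directed landscape $\cL$.
\end{thm}

\begin{thm}[Entanglement of states]\label{state}
In the setting of Theorem \ref{main}, prepare at time $0$ initial states for which $f_q(y):=-S_0([yD])/\sigma$ converges locally uniformly to a continuous function $f$. Then for $0<t\le 1$ and $x\in\R$,
\[
-\sigma^{-1}\big(S_{[tT]}([xD])-v_q[tT]\big)\ \longrightarrow\ \sup_{y\in\R}\big(f(y)+\cL(0,y;t,x)\big)
\]
in finite-dimensional distributions, jointly with the convergence in Theorem \ref{main}.
\end{thm}

A product state has $f=0$. The variable $\cL(0,0;1,0)$ has the GUE Tracy--Widom law \cite{DOV}, and $2^{2/3}\sup_y\cL(0,y;1,0)$ has the GOE law \cite{Joh}. We obtain:

\begin{cor}\label{tw}
For $T$ as above and a product initial state,
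\[
\frac{v_qT-S_T(0)}{(T/128q^8)^{1/3}}\stackrel{d}{\to}\mathrm{TW}_{\rm GOE},\qquad
\frac{v_qT+4\log q-S^{\rm op}(0,0;T,0)}{(T/32q^8)^{1/3}}\stackrel{d}{\to}\mathrm{TW}_{\rm GUE}.
\]
\end{cor}

\begin{rk}
Two features of these statements deserve comment.
\begin{enumerate}
\item A single landscape governs all the initial states. Theorem \ref{state} is therefore the minimal membrane formula of \cite{NRVH,JHN} at the precision of the fluctuations. The reason is that every state feels the same noise to leading order, namely the operator purity \cite{Zan} of the individual gates. See \eqref{omega}.
\item That noise has standard deviation of order $q^{-2}$, so KPZ fluctuations need a depth much larger than $q^8$ to develop. The upper limit $q^{17/2}$ comes from the proof. The conjecture for \emph{fixed} $q$ is not proved here, and we say nothing about the von Neumann entropy.
\end{enumerate}
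\end{rk}

We now describe earlier work; see \cite{FKNV} for a review. The evidence in \cite{NRVH} consists of simulations, heuristic arguments, and a solvable $q=\infty$ model in which the gates are \emph{placed} at random. The mean purity of the brickwork circuit was computed in \cite{NVH,vK}. The authors of \cite{vK} suggested from their numerics that KPZ behavior might need a random geometry. The closest work to ours is that of Zhou and Nahum \cite{ZN}. Using the replica trick, they mapped $S_t$ at large $q$ to a weakly disordered directed polymer, and predicted the KPZ constants, including the last term of $v_q$. We know of no rigorous result in the literature on the fluctuation exponent or the limit law for this circuit.

For classical polymers with independent weights, convergence to \eqref{she} at inverse temperature $T^{-1/4}$ is due to \cite{AKQ}. One-point GUE limits at inverse temperature $T^{-\alpha}$, for certain $\alpha<1/4$, were obtained by Lindeberg replacement from the log-gamma polymer in \cite{KQ,Ran}. Those results do not apply here, because the weights in our polymer are functions of the whole quantum state.

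\subsection{The limits of the replica method}
Replica calculations give the integer moments of $Z_T$. For \eqref{she} such moments grow too quickly to determine the law, and in our regime they come from rare circuits. By Corollary \ref{tw}, the typical purity is smaller than its mean by a factor of about $\exp(-T/384q^8)$. An approximation whose additive error is polynomially small in $q$ is then of no use. We need multiplicative errors, and they must be summable over $T$ layers.

\subsection{Main ideas of the proof}
The starting point is the method of Das, Drillick and Parekh \cite{DDP} for random walks in random environments, which builds on \cite{BG}. They show that their field solves a discrete heat equation forced by a martingale. They then identify the quadratic variation of that martingale with a multiple of the squared field, by a computation involving a bounded number of replicas. Neither a chaos expansion nor the high moments are needed to identify the limit.

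We follow the same plan for the normalized purity $W_t$, which satisfies
\[
W_t(x)=\tfrac12\big(W_{t-1}(x-1)+W_{t-1}(x+1)\big)+M_t(x).
\]
The conditional variance of $M_t(x)$ is not a function of $W$. It is an observable of four copies of the state, and its evolution is given by the $S_4$-valued spin model of \cite{NVH,ZN}. We combine at most six steps of that model with a deterministic inequality, and find that $M_t(x)$ equals $\omega_{t,x}W_{t-2}(x)$ up to a small error. Here the $\omega_{t,x}$ are iid. This estimate holds whatever the state was seven layers earlier.

At our depths there is no limiting SPDE, so a comparison replaces the martingale problem of \cite{DDP}. The function $e^{-X}$ is convex, so adding variance to $X$ increases its mean. We exchange the layers of the circuit one at a time for unit time steps of \eqref{she}. If $b$ is chosen slightly too large or slightly too small, each exchange moves the Laplace transform in a known direction. The error in the variance therefore never has to be summed. It appears only as a small change of $b$. Convex comparison of this type goes back to Kahane \cite{Kah}, and was used for polymers by Junk \cite{Junk}.

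\subsection*{Organization} Section \ref{s2} derives the discrete heat equation, and Section \ref{s3} proves the key estimate on its noise. Section \ref{s4} shows that the discrete and continuum fields are nearly constant on short scales. Section \ref{s5} contains the comparison theorem, and Section \ref{s6} deduces Theorems \ref{main} and \ref{state}. A glossary follows.

\subsection*{Notations and conventions}
Throughout, $q$ is large. The constants $C,c>0$ may change from line to line, but never depend on $q$, on the initial state, or on the position in space-time. We write $\F_t$ for the $\sigma$-algebra generated by the first $t$ layers, $\|\cdot\|_p$ for the $L^p$ norm of a random variable, and $\|\cdot\|$ for the Hilbert--Schmidt norm. We put $Pf(x):=\frac12(f(x-1)+f(x+1))$. The kernel of $P^m$ is $p_m$, and $\g_t$ is the Gaussian density of variance $t$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $C_Kq^{-K}$ for every $K$. Polynomially many such events hold simultaneously w.o.p.

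\section{A discrete heat equation for the purity}\label{s2}

\subsection{Haar estimates} We need two facts about Haar unitaries.

\begin{lem}\label{hyper}
Let $U_1,\dots,U_k$ be independent Haar elements of $U(n)$. Let $f$ be a linear combination of matrix coefficients of $\bigotimes_j(U_j^{\otimes2}\otimes\bar U_j^{\otimes 2})$. Then $\|f\|_p\le C(p,k)\|f\|_2$ for $p\ge2$, uniformly in $n$.
\end{lem}

\begin{proof}
With the Hilbert--Schmidt metric, $U(n)^k$ satisfies a logarithmic Sobolev inequality with constant $C/n$ \cite{MM}. By Gross's theorem \cite{Gro}, its Laplacian $\mathsf L$ satisfies $\|e^{u\mathsf L}h\|_p\le\|h\|_2$ for $u=Cn^{-1}\log(p-1)$.

An orthonormal basis $(X_a)$ of $\mathfrak u(n)$ has $\sum_aX_a^2=-nI$. In $U^{\otimes2}\otimes\bar U^{\otimes 2}$, each $X_a$ acts as a sum of four commuting anti-Hermitian operators, so the Casimir operator has norm at most $16n$. Thus $\mathsf L$ preserves our space of functions and has spectrum in $[-16kn,0]$ there. Taking $h=e^{-u\mathsf L}f$ gives $\|f\|_p\le e^{16knu}\|f\|_2$.
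\end{proof}

Let $H=\mathbb C^q\otimes\mathbb C^q$. On $H\otimes H$, let $F$ exchange the two copies of $H$, and let $F_1$ exchange only the two copies of the first qudit. Define
\[
\kappa:=\frac{2q}{q^2+1},\qquad \Delta(U):=(U^*)^{\otimes2}F_1U^{\otimes2}-\frac\kappa2(I+F).
\]

\begin{lem}\label{onegate}
For a Haar unitary $U$ on $H$ we have $\E\Delta(U)=0$. For every operator $B$ on $H\otimes H$,
\[
\E|\Tr B\Delta(U)|^2\le Cq^{-4}\|B\|^2,\qquad \E\big(\Tr F_1\Delta(U)\big)^2=2+O(q^{-2}).
\]
\end{lem}

\begin{proof}
Put $n=q^2$. Let $\Pi_\pm=\frac12(I\pm F)$, which has rank $m_\pm=\frac12n(n\pm1)$. Under conjugation by $U^{\otimes 2}$, the space of operators on the range of $\Pi_\pm$ splits into three irreducible representations: the trivial one, the adjoint one, and a third one $\mathcal V_\pm$ of dimension $d_\pm=m_\pm^2-n^2$.

The operator $F_1$ commutes with $F$, and $\Tr F_1=\Tr F_1F=q^3$. Hence its trivial component is $\frac\kappa2(I+F)$. The adjoint representations consist of the operators $\Pi_\pm(A\otimes I+I\otimes A)$ with $\Tr A=0$. These are orthogonal to $F_1$, because the partial traces of $F_1$ and of $F_1F$ over either copy of $H$ are multiples of the identity.

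It follows that $\Delta(I)=Y_++Y_-$ with $Y_\pm\in\mathcal V_\pm$, where $\|Y_+\|^2=m_+-q^6/m_+$ and $\|Y_-\|^2=m_-$. The representations $\mathcal V_\pm$ are inequivalent, so Schur orthogonality gives
\[
\E|\Tr B\Delta(U)|^2=\sum_\pm d_\pm^{-1}\|B_\pm\|^2\|Y_\pm\|^2,
\]
where $B_\pm$ is the projection of $B^*$ on $\mathcal V_\pm$. Both claims follow, since $B_\pm=Y_\pm$ when $B=F_1$.
\end{proof}

\subsection{The equation}
Fix an initial state prepared at time $s$. For $t\ge s$ and $x\equiv t$, define
\[
W_t(x):=\kappa^{-(t-s)}Z_t(x),\qquad M_t:=W_t-PW_{t-1},\qquad \zeta_t:=M_t/PW_{t-1},
\]
where the last two definitions require $t>s$. Note that $W_s\le1$. We also introduce the iid centered variables
\begin{equation}\label{omega}
\omega_{t,x}:=\kappa^{-2}q^{-4}\Tr F_1\Delta(U_{t,x}),\qquad \beta^2:=\E\,\omega_{t,x}^2=\tfrac18q^{-4}\big(1+O(q^{-2})\big).
\end{equation}
They do not depend on the initial state.

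Let $A$ be everything to the left of the bond $x-1$, and let $H$ be the space of the sites $x\pm\frac12$. Let $\rho$ be the reduced density matrix of $\psi_{t-1}$ on $A\otimes H$, and let $F_A$ exchange two copies of $A$. Set
\[
X:=\Tr_{A\otimes A}\big(F_A\,\rho\otimes\rho\big).
\]
This is an $\F_{t-1}$-measurable Hermitian operator on $H\otimes H$, and
\[
\Tr X=Z_{t-1}(x-1),\qquad \Tr XF_1=Z_{t-1}(x),\qquad \Tr XF=Z_{t-1}(x+1).
\]
Since $\|F_1\|^2=q^4$, we have the orthogonal decomposition
\begin{equation}\label{orth}
X=q^{-4}Z_{t-1}(x)F_1+X^\perp,\qquad \|X^\perp\|^2=\Tr X^2-q^{-4}Z_{t-1}(x)^2 .
\end{equation}

\begin{prop}\label{dshe}
Given $\F_{t-1}$, the variable $M_t(x)$ is a centered function of the single gate $U_{t,x}$, and
\begin{equation}\label{crude}
\E[\zeta_t(x)^2\mid\F_{t-1}]\le Cq^{-2}.
\end{equation}
For $t\ge s+2$ we have $M_t(x)=\omega_{t,x}W_{t-2}(x)+\cE_t(x)$, where
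\begin{equation}\label{errvar}
\E[\cE_t(x)^2\mid\F_{t-1}]\le Cq^{-2}\kappa^{-2(t-1-s)}\|X^\perp\|^2 .
\end{equation}
\end{prop}

\begin{proof}
The other gates of layer $t$ act on one side of the bond $x$. Therefore $Z_t(x)=\Tr[X(U_{t,x}^*)^{\otimes2}F_1U_{t,x}^{\otimes2}]$, and so $M_t(x)=\kappa^{-(t-s)}\Tr X\Delta(U_{t,x})$.

Write $\rho=\sum_{i,j}\rho^{ij}\otimes|i\rangle\langle j|$. The entries of $X$ are the numbers $\Tr\rho^{ij}\rho^{kl}$, so $\|X\|\le\sum_{i,j}\|\rho^{ij}\|^2=Z_{t-1}(x+1)$ by Cauchy--Schwarz. Lemma \ref{onegate} and the bound $\kappa^{-1}\le q$ now give \eqref{crude}.

No gate of layer $t-1$ crosses $x$, so $Z_{t-1}(x)=Z_{t-2}(x)$. Inserting \eqref{orth} gives the decomposition of $M_t(x)$, with $\cE_t(x)=\kappa^{-(t-s)}\Tr X^\perp\Delta(U_{t,x})$. Lemma \ref{onegate} then gives \eqref{errvar}.
\end{proof}

In particular $\E W_t(x)\le1$. By \eqref{crude} and Minkowski's inequality,
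\begin{equation}\label{l2}
\E[W_t(x)^2\mid\F_r]^{1/2}\le(1+Cq^{-2})^{t-r}P^{t-r}W_r(x).
\end{equation}

For a pure state, let $Z(A)$ be the purity of a subsystem $A$. Tracing out one qudit multiplies the purity by at most $q$, by Cauchy--Schwarz. Adding one does the same, since $Z(A)=Z(A^c)$. Hence
\begin{equation}\label{lip}
Z(A)\le q^{|A\triangle B|}Z(B)
\end{equation}
whenever $A$ and $B$ differ only in qudits. Thus $Z_t(x)\ge q^{-1}Z_t(x\pm1)=q^{-1}Z_{t-1}(x\pm1)$. As $\kappa q\le2$, we get the deterministic bound
\begin{equation}\label{half}
W_t(x)\ge\tfrac12W_{t-1}(x\pm1).
\end{equation}

\section{Estimates for the four-replica chain}\label{s3}

The aim of this section is to show that $X^\perp$ is small. Let $d$ be the distance on $S_4$ generated by transpositions, let $e$ be the identity, and put $\alpha:=(12)(34)$ and $\alpha':=(13)(24)$.

\begin{defn}
A \emph{configuration} $\pi=(\pi_i)$ assigns an element of $S_4$ to each site. It equals $\alpha$ far to the left and on the left reference system, and equals $e$ far to the right and on the right reference system. A \emph{wall} is a bond $x$ with $\pi_{x-1/2}\ne\pi_{x+1/2}$. The distance between the two extreme walls is $\wid\pi$, and
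\[
\len\pi:=\sum_xd(\pi_{x-1/2},\pi_{x+1/2}).
\]
We put $O_\pi(\psi):=\langle\psi^{\otimes4},R(\pi)\psi^{\otimes4}\rangle$, where $R(\pi)$ permutes the four copies of site $i$ by $\pi_i$.
\end{defn}

The length of a configuration is even and at least $2$. We have $\Tr X^2=O_{\pi^0}(\psi_{t-1})$, where $\pi^0$ equals $\alpha$ to the left of $x-1$, equals $\alpha'$ on the sites $x\pm\frac12$, and equals $e$ to the right of $x+1$. This configuration has length $4$ and width $2$.

\begin{lem}\label{det}
For every pure state $\psi$ and every configuration $\pi$,
\[
|O_\pi(\psi)|\le q^{\frac14\min(4,\,\len\pi-2)\wid\pi}\ \max_{y\text{ a wall of }\pi}Z(y)^2 .
\]
\end{lem}

\begin{proof}
For $j=1,\dots,4$ let $A_j$ be the subsystem on which $\pi_i(j)\ne j$. Write $O_\pi$ as a contraction of four copies of $|\psi\rangle\langle\psi|$. Summing the indices that join copy $j$ to itself turns that copy into the reduced density matrix $\rho_{A_j}$. Each remaining index occurs in exactly two different factors. The generalized Cauchy--Schwarz inequality \cite{Fin} therefore gives
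\[
|O_\pi|\le\prod_j\|\rho_{A_j}\|=\prod_jZ(A_j)^{1/2}.
\]

Each $A_j$ has an odd number of boundary bonds, and all of them are walls of $\pi$. Permutations at distance $d$ disagree on at most $2d$ points, so the four sets have at most $2\len\pi$ boundary bonds in total. Hence at most $\min(4,\len\pi-2)$ of them have more than one.

If $A_j$ has a single boundary bond $y$, then $Z(A_j)=Z(y)$. Otherwise let $y<y'$ be its extreme boundary bonds. The sets $A_j\triangle(-\infty,y)$ and $A_j\triangle(-\infty,y')$ partition the sites between $y$ and $y'$, so one of them has at most $\frac12\wid\pi$ elements. By \eqref{lip}, $Z(A_j)\le q^{\frac12\wid\pi}\max(Z(y),Z(y'))$.
\end{proof}

Next we average over one layer. The Weingarten formula \cite{CS} states that for $a,a'\in S_4$ and $U$ Haar on $H$,
\[
\E\big[(U^*)^{\otimes4}\big(R(a)\otimes R(a')\big)U^{\otimes4}\big]=\sum_{u\in S_4}J(a,a';u)\,R(u)\otimes R(u),
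\]
where
\[
J(a,a';u)=\sum_{u'\in S_4}\mathrm{Wg}(u^{-1}u')\,q^{8-d(a,u')-d(a',u')}.
\]
The Weingarten function in dimension $q^2$ satisfies $|\mathrm{Wg}(u^{-1}u')|\le Cq^{-8-2d(u,u')}$ and $\mathrm{Wg}(e)=q^{-8}(1+O(q^{-4}))$. By the triangle inequality,
\begin{equation}\label{J}
|J(a,a';u)|\le Cq^{-d(a,u)-d(a',u)},\qquad J(a,a';a)=J(a',a;a)=q^{-d(a,a')}\big(1+O(q^{-2})\big).
\end{equation}
When $a=a'$ the operator commutes with $U^{\otimes4}$ and is unchanged.

\begin{lem}\label{step}
Suppose that all walls of $\pi$ have the parity of $r$. Then
\[
\E[O_\pi(\psi_r)\mid\F_{r-1}]=\sum_{\pi'}J(\pi,\pi')\,O_{\pi'}(\psi_{r-1}),
\]
where $\pi'$ is obtained by giving a common value to the two sites adjacent to each wall of $\pi$. The walls of $\pi'$ have the parity of $r-1$ and are adjacent to walls of $\pi$. With $c(\pi,\pi'):=\sum_id(\pi_i,\pi'_i)$,
\[
|J(\pi,\pi')|\le C^{\#\{\text{walls of }\pi\}}q^{-c(\pi,\pi')},\qquad c(\pi,\pi')\ge\max(\len\pi,\len\pi').
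\]
\end{lem}

\begin{proof}
Average each gate of layer $r$ and use \eqref{J}. The triangle inequality at the bonds of parity $r$, where $\pi'$ has no wall, gives $c\ge\len\pi$. At the other bonds, where $\pi$ has no wall, it gives $c\ge\len\pi'$.
\end{proof}

\begin{prop}[Key estimate]\label{key}
For every initial state, $t\ge s+7$ and $p\ge2$,
\[
\E\big[|\cE_t(x)|^p\mid\F_{t-7}\big]^{1/p}\le C_p\,q^{-5/2}\,P^7W_{t-7}(x).
\]
\end{prop}

\begin{proof}
Take $s=0$ and write $\bar W:=P^7W_{t-7}(x)$. Given $\F_{t-7}$, the variable $\cE_t(x)$ depends on at most $28$ gates and has the form required in Lemma \ref{hyper}. So we may take $p=2$. By \eqref{errvar} and \eqref{orth}, it is enough to prove
\begin{equation}\label{goal}
\kappa^{-2(t-1)}\,\E\big[O_{\pi^0}(\psi_{t-1})-q^{-4}Z_{t-2}(x)^2\mid\F_{t-7}\big]\le Cq^{-3}\bar W^2 .
\end{equation}

\textbf{Step 1. Expansion.} Apply Lemma \ref{step} repeatedly. This produces histories $\pi^0,\pi^1,\dots$, with $\pi^j$ evaluated on $\psi_{t-1-j}$. We stop a history at the first $j\ge1$ at which one of the following holds:
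\[
\text{(a) }\len\pi^j=2;\qquad\text{(b) }j\ge4\text{ and }\len\pi^j=4;\qquad\text{(c) }j=6 .
\]
The number of stopped histories is bounded. The walls of $\pi^j$ lie within distance $j+1$ of $x$, so $\wid\pi^j\le2j+2$. For each such wall $y$, \eqref{l2} gives $\E[W_{t-1-j}(y)^2\mid\F_{t-7}]\le C\bar W^2$.

Let $c_i:=c(\pi^{i-1},\pi^i)$. Before stopping, every $c_i$ is at least $4$. By Lemma \ref{det} and the bound $\kappa^{-2}\le q^2$, a history stopped at $j$ contributes at most $Cq^{\chi}\bar W^2$ to $\kappa^{-2(t-1)}\E[O_{\pi^0}(\psi_{t-1})\mid\F_{t-7}]$, where
\[
\chi=-\sum_{i=1}^j(c_i-2)+\tfrac14\min(4,\len\pi^j-2)\,(2j+2).
\]

\textbf{Step 2. Histories with $j\ge2$.} In case (a) we have $\chi\le-4$. In case (b) we have $\chi\le-2j+(j+1)\le-3$. In case (c), both $\pi^4$ and $\pi^5$ have length at least $6$. Hence $c_4,c_5,c_6\ge6$, and $\chi\le-18+14=-4$.

\textbf{Step 3. Histories with $j=1$.} Here $\len\pi^1=2$. Let $u$ and $u'$ be the values of $\pi^1$ on the gates at $x-1$ and $x+1$. They lie on a geodesic from $\alpha$ to $e$, so they belong to $\{\alpha,(12),(34),e\}$. The distances from $\alpha'$ to these four elements are $2,3,3,2$. Therefore
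\[
c_1=d(\alpha,u)+d(u,\alpha')+d(\alpha',u')+d(u',e)\ge6,
\]
and $\chi\le-4$, unless $(u,u')=(\alpha,e)$. In that remaining case $O_{\pi^1}(\psi_{t-2})=Z_{t-2}(x)^2$, and the weight is $q^{-4}(1+O(q^{-2}))$ by \eqref{J}. This cancels the second term of \eqref{goal}, up to an error $Cq^{-4}\bar W^2$.
\end{proof}

From now on we put $\e:=q^{-2/5}$.

\begin{cor}\label{good}
For each $(t,x)$ with $t>s$, we have $|\zeta_t(x)|\le\e$ w.o.p. If $t\ge s+7$, then w.o.p.
\[
\E[\cE_t(x)^2\mid\F_{t-1}]^{1/2}\le\e\beta\,PW_{t-1}(x),\qquad\E[\zeta_t(x)^2\mid\F_{t-1}]^{1/2}\le3\beta .
\]
\end{cor}

\begin{proof}
By \eqref{crude} and Lemma \ref{hyper} we have $\|\zeta_t(x)\|_p\le C_pq^{-1}$, so the first claim follows from Markov's inequality. By \eqref{half}, $P^7W_{t-7}(x)\le2^6PW_{t-1}(x)$. The second claim then follows from Proposition \ref{key} and the inequalities of Jensen and Markov, since $q^{-5/2}\le Cq^{-1/10}\e\beta$. The third follows from the second, since $W_{t-2}(x)\le2PW_{t-1}(x)$.
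\end{proof}

\section{Local regularity estimates}\label{s4}

In this section and the next we assume $q^8\le T\le q^{17/2}$, and we fix the scales
\[
\ell:=q^{21/10},\qquad R:=q^{10/3},\qquad w:=2q^6 .
\]
They satisfy
\begin{equation}\label{rel}
\ell^{-4}=\e q^{-8},\qquad \ell R/w\le\e,\qquad R^2/w=\tfrac12q^{2/3},\qquad\beta w^{1/4}\le Cq^{-1/2}.
\end{equation}

\begin{defn}
A quantity is \emph{negligible} if its absolute value is at most $\exp(-cq^{3/5})$. For $Y,Y'\ge0$ we write $Y\approx Y'$ if $|Y-Y'|\le C\e Y'$ up to a negligible term.
\end{defn}

The relation $\approx$ is symmetric and transitive, after changing the constants. It is preserved by sums and integrals of polynomial extent, and by products of factors bounded by $\exp(Cq^{11/20})$. We use Markov's inequality in two ways. A nonnegative variable with mean at most $\exp(-cq^{2/3})$ is negligible w.o.p., and one with polynomially bounded mean is at most $\exp(q^{1/2})$ w.o.p.

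By Stirling's formula and \eqref{rel}, for $m\in\{w-1,w\}$, $|z|\le3R$, $z\equiv m$ and real $z'$ with $|z-z'|\le4\ell$,
\begin{equation}\label{lclt}
p_m(z)=2\g_m(z')\,(1+O(\e)).
\end{equation}

\begin{lem}\label{regW}
Let $s+w-1\le t\le T$. Then w.o.p., for all $x,x'\in[-4T,4T]$ of the parity of $t$ with $|x-x'|\le4\ell$, we have $W_t(x)\approx W_t(x')$. If $t\ge s+w$, we also have $W_t(x)\approx P^wW_{t-w}(x)$.
\end{lem}

\begin{proof}
Let $m\in\{w-1,w\}$ with $t_0:=t-m\ge s$. Iterating $W_r=(1+\zeta_r)PW_{r-1}$ gives
\[
W_t(x)=\sum_yW_{t_0}(y)K(y,x),
\]
where $K(y,x)\ge0$ is the sum over walks from $(t_0,y)$ to $(t,x)$ of $2^{-m}\prod(1+\zeta)$. We have $\E[K(y,x)\mid\F_{t_0}]=p_m(x-y)$. Hence the terms with $|x-y|>R$ have total mean at most $2e^{-R^2/2m}$, and are negligible w.o.p. The same is true with $p_m$ in place of $K$. By \eqref{lclt}, both claims will follow once we show that w.o.p.
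\begin{equation}\label{Kp}
|K(y,x)-p_m(x-y)|\le\e\,p_m(x-y)\qquad\text{when }|x-y|\le R .
\end{equation}

For $r\ge s+7$, replace $\zeta_r(z)$ by $0$ when its conditional variance given $\F_{r-1}$ exceeds $9\beta^2$. By Corollary \ref{good}, w.o.p.\ this does not change $K(y,x)$. The modified variables are still conditionally centered and independent within a layer. By Lemma \ref{hyper} they have conditional $L^p$ norm at most $C_pa_r$, where $a_r=\beta$, except in at most six layers, where $a_r=q^{-1}$.

Shift time so that $t_0=0$. Let $N_r(z)$ be the partition function from $(0,y)$ to $(r,z)$ without its last weight. Then
\[
N_r(z)=p_r(z-y)+\sum_{0<r'<r}\sum_{z'}p_{r-r'}(z-z')\,\zeta_{r'}(z')N_{r'}(z'),
\]
and $K(y,x)$ obeys the same formula with $(r,z)=(m,x)$ and the term $r'=m$ included. These are sums of martingale differences. By the inequalities of Burkholder and Minkowski, the squared $L^p$ norm of such a sum is at most $C_p$ times the sum of the squared $L^p$ norms of its terms. Iterating,
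\begin{equation}\label{bridge}
\Big\|\frac{K(y,x)}{p_m(x-y)}-1\Big\|_p^2\le2\Big(\mathbf E\prod_{r=1}^m\big(1+C_pa_r^2\mathbf 1_{\{B_r=B'_r\}}\big)-1\Big),
\end{equation}
where $B$ and $B'$ are independent random walk bridges from $(0,y)$ to $(m,x)$.

Realize the bridge by conditioning the walk with drift $(x-y)/m$. The $r$-step probabilities of that walk are at most $C(r+1)^{-1/2}$, and it ends at $x$ with probability at least $cm^{-1/2}$. So for $0=r_0<r_1<\dots<r_k\le r_{k+1}=m$,
\[
\mathbf P\big(B_{r_j}=B'_{r_j}\text{ for }1\le j\le k\big)\le C^{k+1}\sqrt m\,\prod_{j=0}^k(r_{j+1}-r_j+1)^{-1/2}.
\]
One of the gaps is at least $m/(k+1)$, so the sum of this bound over $r_1,\dots,r_k$ is at most $(C\sqrt m)^k$ for $k\ge1$. The right side of \eqref{bridge} is therefore at most
\[
2\Big((1+C_pq^{-2})^6\sum_{k\ge0}(C_p\beta^2\sqrt m)^k-1\Big)\le C_pq^{-1}.
\]
Markov's inequality with large $p$ gives \eqref{Kp}.
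\end{proof}

We turn to \eqref{she}, with $\frac14q^{-2}\le b\le q^{-2}$, and write $\cZ=\cZ_b$. We use the following standard facts; see \cite{AJRS}. The field $\cZ$ is positive and continuous, satisfies the Chapman--Kolmogorov equation, and is independent over disjoint time intervals. The ratio $\tilde\cZ:=\cZ(s,y;t,x)/\g_{t-s}(x-y)$ has mean one, and its law as a process in $(y,x)$ is invariant under translations of $\R^2$. With $\gamma:=b(t-s)^{1/4}$,
\begin{equation}\label{shemom}
\|\tilde\cZ\|_2\le Ce^{C\gamma^4},\qquad\text{and}\qquad\|\tilde\cZ-1\|_p\le C_p\gamma\quad\text{if }\gamma\le1 .
\end{equation}
Finally, let $\gamma\le1$ and measure $(y,x)$ in units of $\sqrt{t-s}$. Then the $\frac14$-H\"older seminorm of $\tilde\cZ$ on a unit square has $L^p$ norm at most $C_p$.

\begin{lem}\label{regG}
Let $t\le T$ and $|x_0|\le T$. Put $G_n(y):=\cZ(n,y;t,x_0)$ and $G_t:=\delta_{x_0}$. For $0\le n\le t-w$, w.o.p., for all $y,y'\in[-4T,4T]$ with $|y-y'|\le4\ell$,
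\[
G_n(y')\approx G_n(y)\approx(\g_w*G_{n+w})(y),\qquad G_n(y)+\int G_n\le C\exp(q^{1/2}).
\]
\end{lem}

\begin{proof}
We have $G_n(y)=\int\cZ(n,y;n+w,x)\,G_{n+w}(dx)$. The masses of $G_n$ and $G_{n+w}$ have mean one, so they are at most $\exp(q^{1/2})$ w.o.p.

On this time interval $\gamma\le Cq^{-1/2}$. Apply \eqref{shemom} on a grid of rescaled mesh $q^{-4}$, and use the H\"older bound between grid points. This shows that w.o.p.\ $|\tilde\cZ-1|\le\e$ for all $|x|,|y|\le5T$. Next, sum over squares of side $\sqrt w$. This shows that the supremum of $\cZ(n,y;n+w,x)$ over $|y|\le4T$ and $|x-y|>R$ has mean at most $\exp(-cq^{2/3})$.

Thus $G_n(y)\approx(\g_w*G_{n+w})(y)$, which also gives the upper bound. To compare $y$ with $y'$, note that $\g_w(x-y')=\g_w(x-y)(1+O(\e))$ when $|x-y|\le2R$, and that both are negligible otherwise.
\end{proof}

\section{A general theorem for comparing Laplace transforms}\label{s5}

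Fix $m\in\mathbb N$. For each $1\le i\le m$, take even integers $s_i,t_i,x_i$ with $0\le s_i$, $s_i+2w<t_i\le T$ and $|x_i|\le T$. Take also an initial state prepared at time $s_i$, and let $W^i$ be its normalized purity. All $m$ states evolve under the same gates. Define
\[
b_\pm^2:=2\beta^2\big(1\pm q^{-3/8}\big),\qquad\cU^i_\pm:=2\sum_{y\in2\Z}W^i_{s_i}(y)\,\cZ_{b_\pm}(s_i,y;t_i,x_i).
\]

\begin{thm}\label{compare}
There is $C=C(m)$ such that the following holds with $\theta:=C\e T/q^8$. Uniformly over the above data and over $0\le\lambda_i\le\exp(q^{11/20})$,
\[
\E\exp\Big(-e^{\theta}\sum_i\lambda_i\cU^i_-\Big)-o(1)\ \le\ \E\exp\Big(-\sum_i\lambda_iW^i_{t_i}(x_i)\Big)\ \le\ \E\exp\Big(-e^{-\theta}\sum_i\lambda_i\cU^i_+\Big)+o(1).
\]
\end{thm}

We begin with a second order expansion.

\begin{lem}\label{taylor}
Let $Y\ge0$ have mean $A$ and variance $V$. Suppose that $\sqrt V\le Cq^{-1}A$ and that $\|Y-A\|_p\le C_p\sqrt V$ for all $p$. Then for every $K$,
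\[
\big|\E e^{-Y}-e^{-A}(1+\tfrac12V)\big|\le q^{-1/2}e^{-A}V+C_Kq^{-K}.
\]
\end{lem}

\begin{proof}
Suppose that $A\ge q^{1/4}$. Then $\E e^{-Y}\le e^{-A/2}+\mathbb P(Y\le A/2)$ and $e^{-A}(1+V)\le e^{-A}(1+A^2)$ are both $O(q^{-K})$.

Otherwise $\sqrt V\le Cq^{-3/4}$. With $Y_0=Y-A$ and any $p\ge2$,
\[
\big|e^{-Y}-e^{-A}(1-Y_0+\tfrac12Y_0^2)\big|\le Ce^{-A}|Y_0|^3+C|Y_0|^p,
\]
as one sees by treating $|Y_0|\le1$ and $|Y_0|>1$ separately. Take expectations, with $p$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compare}]
Let $b$ be $b_+$ or $b_-$, and take the white noise independent of the gates. We allow $\lambda_i\le\exp(2q^{11/20})$ during the proof, so that the $\lambda_i$ may be multiplied by $e^{\theta}$. Put $G^i_n(y):=\cZ(n,y;t_i,x_i)$. Let $\varphi:=\ell^{-1}\varphi_0(\cdot/\ell)$, where $\varphi_0$ is a smooth even probability density supported in $[-1,1]$.

All the sums and integrals below may be restricted to $[-3T,3T]$. Indeed, \eqref{l2} gives $\|W^i_n(z)\|_2\le\exp(CT/q^2)$. For $|y|>2T$, \eqref{shemom} bounds the $L^2$ norms of $G^i_n(y)$ and of its Gaussian smoothings by $C\exp(CT/q^8-cy^2/T)$. Since $W$ and $G$ are independent, the region outside $[-3T,3T]$ contributes at most $e^{-cT}$ in expectation to each quantity below. Inside that interval we work on the event of overwhelming probability given by Corollary \ref{good} and Lemmas \ref{regW} and \ref{regG}, on which we may also assume $W^i_n\le\exp(q^{1/2})$.

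\medskip
\textbf{Step 1. Interpolation.} For $s_i+w\le n\le t_i-w$, define
\[
Y^i_n:=2\sum_{z\equiv n}W^i_n(z)\,(\varphi*G^i_n)(z).
\]
This uses the circuit up to time $n$ and the white noise after time $n$. Define also
\[
Y^i_{\rm early}:=2\sum_yW^i_{s_i}(y)\,(\g_w*G^i_{s_i+w})(y),\qquad Y^i_{\rm late}:=P^wW^i_{t_i-w}(x_i).
\]
We claim that w.o.p.
\begin{equation}\label{junction}
\cU^i\approx Y^i_{\rm early}\approx Y^i_{s_i+w},\qquad Y^i_{t_i-w}\approx Y^i_{\rm late}\approx W^i_{t_i}(x_i).
\end{equation}
The first relation follows from Lemma \ref{regG} and the last from Lemma \ref{regW}. For the second, those lemmas give
\[
Y^i_{s_i+w}\approx2\sum_yW^i_{s_i}(y)\sum_zp_w(z-y)G^i_{s_i+w}(z).
\]
The inner sum is $\approx(\g_w*G^i_{s_i+w})(y)$, by \eqref{lclt} and the regularity of $G^i_{s_i+w}$. For the third, use $2(\varphi*G^i_{t_i-w})(z)\approx2\g_w(z-x_i)\approx p_w(z-x_i)$.

Call $i$ \emph{active} at time $n$ if $s_i+w\le n<t_i-w$. Define
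\[
\Xi_n:=\sum_{i:\,n<s_i+w}\lambda_iY^i_{\rm early}+\sum_{i\text{ active}}\lambda_iY^i_n+\sum_{i:\,n\ge t_i-w}\lambda_iY^i_{\rm late}.
\]
Let $\Xi'_n$ be the same sum with $Y^i_{n+1}$ in place of $Y^i_n$ for the active $i$. Then $\Xi'_n=\Xi_{n+1}$ except for at most $2m$ values of $n$, and for those values $\Xi'_n\approx\Xi_{n+1}$ by \eqref{junction}. Also $\Xi_0\approx\sum_i\lambda_i\cU^i$ and $\Xi_T\approx\sum_i\lambda_iW^i_{t_i}(x_i)$.

We will show that, with $\delta:=C\ell^{-4}$,
\begin{equation}\label{onestep}
\begin{aligned}
\E e^{-\Xi'_n}&\ge\E\exp(-e^{\delta}\Xi_n)-C_Kq^{-K}&&\text{if }b=b_-,\\
\E e^{-\Xi'_n}&\le\E\exp(-e^{-\delta}\Xi_n)+C_Kq^{-K}&&\text{if }b=b_+.
\end{aligned}
\end{equation}
The theorem follows by chaining these bounds with rescaled $\lambda_i$. The $T$ steps cost a factor $e^{\delta T}=\exp(C\e T/q^8)$, and each of the at most $2m+2$ relations $\approx$ costs a factor $1+C\e$.

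To prove \eqref{onestep}, fix $n$ and condition on $\F_n$ and on the white noise after time $n+1$. The inactive terms are then constant. Let $A,V$ be the conditional mean and variance of $\Xi_n$, and let $A',V'$ be those of $\Xi'_n$. From now on, sums over $i$ run over the active indices, and we write $G^i:=G^i_{n+1}$ and $\bar G^i:=\varphi*G^i$.

\medskip
\textbf{Step 2. The means.} We have
\[
A'-A=2\sum_i\lambda_i\sum_zW^i_n(z)\big(P\bar G^i-\g_1*\bar G^i\big)(z).
\]
A random sign and a standard Gaussian have the same first three moments. So by Taylor's formula, up to a negligible Gaussian tail,
\[
\big|P\bar G^i-\g_1*\bar G^i\big|(z)\le C\sup_{|u|\le\ell}\big|\partial^4\bar G^i(z+u)\big|\le C\ell^{-4}\sup_{|u|\le2\ell}G^i(z+u).
\]
By Lemma \ref{regG}, the last supremum is $\approx(\g_1*\bar G^i)(z)$. Hence w.o.p., up to negligible terms,
\begin{equation}\label{means}
e^{-\delta}A\le A'\le e^{\delta}A .
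\end{equation}

\medskip
\textbf{Step 3. The variance of a layer of gates.} By Proposition \ref{dshe},
\[
\Xi'_n-A'=2\sum_{z\equiv n+1}\eta_z,\qquad\eta_z:=\sum_i\lambda_iM^i_{n+1}(z)\bar G^i(z).
\]
The $\eta_z$ are conditionally independent and centered. By Lemma \ref{hyper}, their conditional $L^p$ norms are at most $C_p$ times their conditional $L^2$ norms. Hence $\|\Xi'_n-A'\|_p\le C_p\sqrt{V'}$ conditionally. Moreover $\sqrt{V'}\le Cq^{-1}A'$ by \eqref{crude}. So Lemma \ref{taylor} applies to $\Xi'_n$.

For $z\equiv n+1$ put
\[
h(z):=\sum_i\lambda_iW^i_{n-1}(z)G^i(z).
\]
By Lemma \ref{regW} and the bound $|\zeta^i_n|\le\e$, we have $W^i_n(z')\approx W^i_{n-1}(z)$ whenever $|z'-z|\le3\ell$. Now write $M^i_{n+1}(z)=\omega_{n+1,z}W^i_{n-1}(z)+\cE^i_{n+1}(z)$, and recall that $\omega_{n+1,z}$ does not depend on $i$. By Corollary \ref{good} and Minkowski's inequality, the conditional standard deviation of $\eta_z$ is $\approx\beta h(z)$. Thus w.o.p.
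\begin{equation}\label{varq}
V'\approx4\beta^2\sum_{z\equiv n+1}h(z)^2 .
\end{equation}

\medskip
\textbf{Step 4. The variance of a unit time of white noise.} Let
\[
\mu^i(y):=2\sum_{z\equiv n}W^i_n(z)\varphi(y-z),
\]
and let $u^i_r$ be the solution of \eqref{she} at time $n+r$ started from $\mu^i$ at time $n$. Then $Y^i_n=\int u^i_1G^i$. The mild form of \eqref{she} gives
\[
\Xi_n-A=b\int_0^1\!\!\int_\R\sum_i\lambda_iu^i_r(y)\,(\g_{1-r}*G^i)(y)\,\xi(n+dr,dy).
\]
By \eqref{shemom}, the conditional $L^p$ distance from the integrand to
\[
h_r(y):=\sum_i\lambda_i(\g_r*\mu^i)(y)\,(\g_{1-r}*G^i)(y)
\]
is at most $C_pb\,h_r(y)$. The It\^o isometry gives $V=(1+O(b))\,b^2\int_0^1\int h_r^2$, and the Burkholder--Davis--Gundy inequality gives $\|\Xi_n-A\|_p\le C_p\sqrt V$ conditionally. Applying \eqref{shemom} to $\cZ(n,\cdot\,;n+1,\cdot)$ gives $\sqrt V\le CbA$. So Lemma \ref{taylor} applies to $\Xi_n$ as well.

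Let $z\equiv n+1$ and $|y-z|\le1$. We have $2\sum_{z'\equiv n}\varphi(\cdot-z')=1+O(1/\ell)$, and Gaussian tails beyond distance $\ell$ are negligible w.o.p. Therefore $(\g_r*\mu^i)(y)\approx W^i_{n-1}(z)$ and $(\g_{1-r}*G^i)(y)\approx G^i(z)$, so that $h_r(y)\approx h(z)$. Each $z$ accounts for an interval of length $2$. Hence w.o.p.
\begin{equation}\label{varc}
V\approx2b^2\sum_{z\equiv n+1}h(z)^2 .
\end{equation}

\medskip
\textbf{Step 5. Conclusion.} Let $b=b_-$. Since $q^{-3/8}$ is much larger than $\e$, $\delta$ and $q^{-1/2}$, the relations \eqref{varq} and \eqref{varc} give
\[
(\tfrac12-q^{-1/2})V'\ge(\tfrac12+q^{-1/2})e^{2\delta}V
\]
up to a negligible term. Combining this with \eqref{means},
\[
e^{-A'}\big(1+(\tfrac12-q^{-1/2})V'\big)\ge e^{-e^\delta A}\big(1+(\tfrac12+q^{-1/2})e^{2\delta}V\big)
\]
up to a negligible term. Here we used that $e^{-A}(1+V)$ and $e^{-A'}(1+V')$ are bounded.

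By Lemma \ref{taylor}, up to $C_Kq^{-K}$, the left side is a lower bound for the conditional mean of $e^{-\Xi'_n}$, and the right side is an upper bound for the conditional mean of $\exp(-e^\delta\Xi_n)$. Both conditional means lie in $[0,1]$, so the exceptional event costs only $C_Kq^{-K}$. This proves the first line of \eqref{onestep}.

For $b=b_+$ we have instead $(\frac12+q^{-1/2})V'\le(\frac12-q^{-1/2})e^{-2\delta}V$ and $A'\ge e^{-\delta}A$, up to negligible terms. The same argument gives the second line.
\end{proof}

\section{Identification of the limit}\label{s6}

For $b>0$ put $\sigma_b:=(b^4T/2)^{1/3}$ and $D_b:=\sqrt{2\sigma_bT}$. Define
\[
\mathfrak h_b(s,y;t,x):=\sigma_b^{-1}\Big(\log\big(b^{-2}\cZ_b(sT,yD_b;tT,xD_b)\big)+\tfrac1{24}b^4T(t-s)\Big).
\]
By scaling, the law of $\mathfrak h_b$ depends only on $b^4T$. We quote two results about the limit $b^4T\to\infty$.
\begin{enumerate}
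\item[(W)] The field $\mathfrak h_b$ converges in law to $\cL$, uniformly on compact subsets of $\{s<t\}$ \cite{Wu}.
\item[(T)] For $t>0$ and $x$ in compact sets, the variables $\sup_y\big(\mathfrak h_b(0,y;t,x)+(y-x)^2/2t\big)$ are tight. This is \cite[Proposition 4.2]{CGH}, combined with the time reversal symmetry of $\cZ_b$.
\end{enumerate}

\begin{proof}[Proof of Theorems \ref{main} and \ref{state}]
Let $H^1_q,\dots,H^m_q$ be finitely many of the rescaled entropies in the two theorems, and let $H^1,\dots,H^m$ be their claimed limits. Let $s_i,t_i,x_i$, and $y_i$ in the operator case, be the corresponding lattice coordinates. For large $q$ they satisfy the hypotheses of Section \ref{s5}.

Given $r\in\R^m$, set
\[
\lambda_i:=\exp\Big(\frac{t_i-s_i}{384\,q^8}-\sigma r_i\Big)\times\begin{cases}q^4&\text{for an operator entanglement,}\\1&\text{for a state as in Theorem \ref{state}.}\end{cases}
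\]
Then $\lambda_i\le\exp(q^{11/20})$, and by \eqref{scales},
\[
\lambda_iW^i_{t_i}(x_i)=\exp\big(\sigma(H^i_q-r_i)\big).
\]

Let $b=b_\pm$. By \eqref{omega}, $b^4=\frac1{16}q^{-8}(1+O(q^{-3/8}))$. Hence $\sigma_b/\sigma\to1$ and $D_b/D\to1$. Since $T/q^8=32\sigma^3$ and $\sigma^2\le q^{1/3}$,
\begin{equation}\label{center}
\theta+T\Big|\frac{b^4}{24}-\frac1{384\,q^8}\Big|\le Cq^{-3/8}\sigma^3\le Cq^{-1/24}\sigma .
\end{equation}
We claim that, jointly in $i$,
\begin{equation}\label{contlim}
\lambda_i\,\cU^i_\pm=\exp\big(\sigma(\tilde H^i_q-r_i)\big)+o_{\mathbb P}(1),\qquad(\tilde H^i_q)_{i\le m}\stackrel d\to(H^i)_{i\le m}.
\end{equation}

In the operator case, $W^i_{s_i}(z)=q^{-|z-y_i|}$ for $|z-y_i|\le\ell$, and $W^i_{s_i}(z)\le q^{-\ell}$ otherwise. Lemma \ref{regG} therefore gives $\cU^i_\pm\approx2\cZ_b(s_i,y_i;t_i,x_i)$. Since $2q^4b^2\to\frac12$ and $\sigma\to\infty$, the claim follows from (W) and \eqref{center}.

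In the case of a state, Lemma \ref{regG} and the tail bound in Section \ref{s5} give
\begin{align*}
\cU^i_\pm&\approx\int_\R e^{\sigma f_q(y/D)}\cZ_b(0,y;t_i,x_i)\,dy\\
&=2\sigma_b^2\,e^{-b^4t_i/24}\int_\R\exp\Big(\sigma f_q\big(uD_b/D\big)+\sigma_b\,\mathfrak h_b\big(0,u;t_i/T,x_i/D_b\big)\Big)\,du .
\end{align*}
Realize (W) as an almost sure limit. On $[-L,L]$, the logarithm of the last integral divided by $\sigma$ then converges to the maximum of $f(u)+\cL(0,u;t,x)$ over that interval, where $(t,x)$ is the limit of $(t_i/T,x_i/D)$. We have $f_q\le0$. So by (T), the same quantity for the region $|u|>L$ tends to $-\infty$ in probability, as $q\to\infty$ and then $L\to\infty$. As $\log\sigma=o(\sigma)$, this proves \eqref{contlim}.

For each $a>0$ and each random vector $H'$, as $\sigma\to\infty$,
\[
\mathbb P\big(H'_i\le r_i-a\ \forall i\big)-o(1)\le\E\exp\Big(-\sum_ie^{\sigma(H'_i-r_i)}\Big)\le\mathbb P\big(H'_i\le r_i+a\ \forall i\big)+o(1),
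\]
with errors that do not depend on $H'$. Let $r$ be a continuity point of the distribution function $\Phi$ of $(H^i)_{i\le m}$. By \eqref{center} and \eqref{contlim}, both outer terms in Theorem \ref{compare} converge to $\Phi(r)$. Hence so does the middle term, which is $\E\exp(-\sum_ie^{\sigma(H^i_q-r_i)})$. Applying the last display to $(H^i_q)$, at continuity points slightly above and below $r$, we conclude that $\mathbb P(H^i_q\le r_i\ \forall i)\to\Phi(r)$.
\end{proof}

\section*{Glossary}
\begin{center}
\begin{tabular}{lll}
\hline
$Z_t$, $S_t$, $S^{\rm op}$ & Purity, R\'enyi entropy, operator entanglement & Section 1\\
$v_q$, $\sigma$, $D$ & Growth rate, height scale, length scale & \eqref{scales}\\
$W_t$, $M_t$, $\zeta_t$ & Normalized purity and its noise & Section \ref{s2}\\
$\omega_{t,x}$, $\beta^2$ & Centered operator purity of a gate, and its variance & \eqref{omega}\\
$\cE_t$ & Remainder of the noise & Proposition \ref{dshe}\\
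$O_\pi$ & Four-replica observable & Section \ref{s3}\\
$\e$, $\ell$, $R$, $w$ & $q^{-2/5}$, $q^{21/10}$, $q^{10/3}$, $2q^6$ & Sections \ref{s3}, \ref{s4}\\
$\cZ_b$, $G_n$ & Fundamental and backward solutions of \eqref{she} & Lemma \ref{regG}\\
$b_\pm$, $\cU^i_\pm$ & The two comparison equations & Section \ref{s5}\\
\hline
\end{tabular}
\end{center}

\end{document}
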